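\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{prop}{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bN}{\overline{\mathcal{N}}}
\newcommand{\BM}{\mathrm{BM}}

\begin{document}

\title{Simplicial Volume of Monotone Lagrangian Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results} \label{S:intro}

This note is about the large-scale topology of Lagrangian submanifolds.
By a theorem of Viterbo and Eliashberg \cite{Kh, EGH}, a Lagrangian
submanifold of a uniruled projective manifold of complex dimension at
least three carries no metric of negative curvature. A closed negatively
curved manifold has positive simplicial volume \cite{Gr1}, so one may ask
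whether the simplicial volume $\|L\|$ of a Lagrangian must vanish. Evans
and K\k{e}dra \cite{EK} proved this for monotone spin Lagrangians in
$\C^n$ under additional topological hypotheses. We show that no such
hypothesis is needed.

Throughout, Lagrangian submanifolds are \textit{closed, connected and of
dimension $n\geq 2$}, and spin manifolds are oriented. We call
$L\subset (M,\omega)$ monotone if $\omega=\lambda\mu$ on $\pi_2(M,L)$
for some $\lambda>0$, where $\mu$ is the Maslov index.

\begin{thm} \label{T:displaceable}
Let $L$ be a monotone spin Lagrangian submanifold of $\C^n$ or, more
generally, a Hamiltonian displaceable one in a tame symplectic manifold.
Then $\|L\|=0$.
\end{thm}

Monotonicity cannot be dropped. Ekholm, Eliashberg, Murphy and Smith
\cite{EEMS} embed $Y\#(S^1\times S^2)$ in $\C^3$ as a Lagrangian for
every closed orientable $3$-manifold $Y$, and $Y$ may be hyperbolic. Some
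condition on the ambient manifold is also necessary, as the zero-section
over a hyperbolic manifold shows. Displaceability, however, can be
replaced by a supply of rational curves.

\begin{thm} \label{T:fano}
Let $L$ be a monotone spin Lagrangian submanifold of a Fano manifold
with a K\"ahler form, or of $T^*S^n$ with $n\geq 3$. Then $\|L\|=0$.
\end{thm}

Both theorems come from one statement about the fundamental class. Let
$K\subset\pi_1(L)$ be the subgroup generated by the elements that have a
finite conjugacy class and are the boundary of a disc of Maslov index
$2$. This subgroup is normal. Put $G=\pi_1(L)/K$.

\begin{thm} \label{T:class}
Under the hypotheses of Theorem~\ref{T:displaceable} or
Theorem~\ref{T:fano}, the image of $[L]$ in $H_n(G;\R)$ is zero.
\end{thm}

Tori show that $G$ cannot be replaced by $\pi_1(L)$. The following
consequences also cover manifolds which simplicial volume does not
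detect, such as Sol manifolds.

\begin{cor} \label{C:topology}
Let $L$ be as in Theorem~\ref{T:displaceable} or Theorem~\ref{T:fano}.
\begin{enumerate}
\item If $[L]\neq0$ in $H_n(\pi_1(L);\R)$, then $L$ bounds a disc of
Maslov index $2$ whose boundary is a nontrivial element of $\pi_1(L)$
with centralizer of finite index.
\item There is no map of nonzero degree from $L$ to a closed oriented
aspherical $n$-manifold whose fundamental group has no nontrivial finite
conjugacy class.
\item If $n=3$, then $L$ is either an aspherical Seifert manifold, or a
connected sum of spherical space forms and copies of $S^1\times S^2$.
\end{enumerate}
\end{cor}

\begin{cor} \label{C:real}
Every spin component of the real locus of a real Fano manifold of
dimension $n\geq2$ has zero simplicial volume and satisfies
Corollary~\ref{C:topology}. For Fano threefolds this applies to every
orientable component.
\end{cor}

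Orientability is needed here: the blow-up of $\C P^2$ at two real points
has a real locus of Euler characteristic $-1$. We do not know whether
spin can be weakened to orientable when $n\geq4$.

The closest earlier work is \cite{EK}. There it is observed that
$\|L\|=0$ whenever the holomorphic discs of index $2$ sweep out $L$ with
nonzero degree. That degree is supplied by a theorem of Damian \cite{Da},
which requires the universal cover of $L$ to have no homology in odd
degrees. Our results include the case where all these degrees vanish, and
the case where there are no discs of index $2$ at all. For aspherical
Lagrangians in $\C^n$, part (1) of Corollary~\ref{C:topology} is due to
Damian \cite{Da}, and without monotonicity to Fukaya and Irie
\cite{Fu, Ir}. Cieliebak and Mohnke \cite{CM} and Tonkonog \cite{To}
relate rational curves to discs of index $2$ on tori. Very recently S.~Li
\cite{Li1, Li2} obtained restrictions that do not use monotonicity. In
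particular he excludes from $\C^n$ the nontrivial connected sums of
even-dimensional spin aspherical manifolds. The examples of \cite{EEMS}
show that results of this kind have to restrict the topology of $L$
further.

Our argument resembles that of Buhovsky \cite{Bu}. He shrinks a Lagrangian in
$T^*S^{2k+1}$ and carries it, with a neighborhood of the zero-section,
into a manifold where it can be displaced. Displacement forces
holomorphic discs to cancel its cohomology, while a degree count in Oh's
spectral sequence limits what they can cancel. He then treats lens spaces
by passing to a covering. We borrow his shrinking step for $T^*S^n$.
In all three settings we study the single class $[L]$,
seen through the covering with group $G$. We carry out a degree count
directly on Gromov's moduli space \cite{Gr2}, which is also how Abouzaid
\cite{Ab} exploits Buhovsky's embedding. The new step is to send each
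disc to the average of its lifted boundary loop. This map forgets almost
everything about a bubble, and it lets a rational curve play the role of
the displacement. The use of probability measures as a model for a
classifying space is familiar from the work of Besson, Courtois and
Gallot \cite{BCG}.

Section~\ref{S:computations} constructs the averaging map and gives a
criterion for the vanishing of $[L]$. In Section~\ref{S:proofs} we verify
this criterion in each of the three settings.

\section{Computation with holomorphic discs} \label{S:computations}

Let $L\subset M$ be monotone and spin. All Maslov indices are even. A
nonconstant holomorphic disc or sphere has index at least $2$, the index
of a sphere being $2c_1$. Homology has real coefficients. Since $K$ is
normal, it makes sense to say that a free loop lies in $K$. We write $D$
for the closed unit disc and $\partial u$ for the boundary loop of a disc
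$u$.

We use three standard facts. First, spaces of holomorphic discs of
bounded energy, possibly with a domain-dependent perturbation, are
compactified by stable maps \cite{Fr, MS}. Second, suppose that two
regular curves meet at a node and that their evaluation maps are
transverse there. Then the nearby curves are parametrized by the nodal
ones together with a gluing parameter. This parameter lies in
$[0,\epsilon)$ for a boundary node and in a complex disc for an interior
node; see \cite[\S4]{BC} and \cite[Chapter 10]{MS}. Third, the spin
structure orients all these spaces, and a nodal stratum inherits the
fibre product orientation, up to a sign that does not depend on the
curves \cite[Chapter 8]{FOOO}.

Fix a generic compatible almost complex structure $J$. Let $\cM$ be the
space of $J$-holomorphic discs $v$ with $\mu(v)=2$ and
$\partial v\notin K$, modulo the automorphisms of $D$ that fix $1$. These
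discs have minimal area, so they are simple \cite{La}. They could only
degenerate to a sphere attached to a constant disc, and this is excluded
because $\partial v$ is not contractible. Hence $\cM$ is a closed
oriented $n$-manifold.

Let $L^{\mathrm{ad}}\to L$ be the covering whose fibre over $x$ is
$\pi_1(L,x)$. The next lemma is the centralizer argument of
\cite{Da, EK}.

\begin{lem} \label{L:degree}
The map $\cM\to L^{\mathrm{ad}}$, $v\mapsto(v(1),[\partial v])$, has
degree zero over every component.
\end{lem}

\begin{proof}
The component through $(x,g)$ has one sheet for each conjugate of $g$. If
$v\in\cM$, then $[\partial v]$ has infinitely many conjugates, by the
definition of $K$. So the closed manifold $\cM$ maps into the noncompact
components.
\end{proof}

We now define the averaging map. Let $\cS$ be the simplex of finitely
supported probability measures on $G$, with the $\ell^1$ metric, and put
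$B=\cS/G$. Barycentric subdivision makes $B$ a CW complex, and we take
its homology as such. The group $G$ acts on the contractible complex
$\cS$ with finite stabilizers, so $H_*(B)=H_*(G;\R)$.

Let $\hat L\to L$ be the covering with group $G$. Choose a smooth
compactly supported function $\rho\geq0$ on $\hat L$ with
$\sum_g\rho(g^{-1}x)=1$ for all $x$. The map
$$P:\hat L\to\cS,\qquad P(x)=\sum_{g\in G}\rho(g^{-1}x)\,\delta_g,$$
is equivariant and descends to $\phi:L\to B$. The class in
Theorem~\ref{T:class} is $\phi_*[L]$.

Consider a smooth disc $u$ with boundary on $L$, called the
\textit{principal component}, with trees of holomorphic discs and spheres
attached at finitely many points. Going once around $\partial D$, and
around the boundary of each tree attached to $\partial D$, we obtain a
loop in $L$. If this loop lies in $K$, we call the whole object a
\textit{configuration}. The loop then lifts to a closed loop in $\hat L$.
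Discard the parts of the lift that run along bubbles. What remains is a
lift $\hat u$ of $u|_{\partial D}$, which may jump by a deck
transformation at each node on $\partial D$. We assign to the
configuration the point
$$\Phi=\int_0^1P\bigl(\hat u(e^{2\pi it})\bigr)\,dt \pmod G$$
of $B$. It is unchanged by rotations of $D$. If the boundary loop is
constant at $x$, then $\Phi=\phi(x)$.

\begin{lem} \label{L:average}
\begin{enumerate}
\item $\Phi$ is continuous under Gromov convergence, and it maps a
compact family into a finite subcomplex of $B$.
\item Consider configurations with $k$ nodes on $\partial D$ whose
principal components lie in a smooth $m$-dimensional family. Their image
under $\Phi$ has Hausdorff dimension at most $m+k$. This bound drops by
one if rotations act on the family, provided that $k\geq1$ or that the
action has no fixed points.
\item If $k=1$ and $\partial u\in K$, then $\Phi$ depends only on $u$.
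\end{enumerate}
\end{lem}

\begin{proof}
(1) Under Gromov convergence the full boundary loops converge uniformly
after reparametrization, and the principal components converge away from
finitely many points. Suitable lifts $\hat u$ therefore stay in a compact
subset of $\hat L$ and converge almost everywhere. Now apply dominated
convergence.

(2) The lift $\hat u$ is determined up to $G$ by $u$, by the positions of
the nodes, and by the jumps. There are countably many choices of jumps.
For each choice, the integral is a locally Lipschitz function of $u$ and
of the positions. For the last claim, restrict to local slices of the
rotation action.

(3) In this case the boundary of the tree also lies in $K$, so $\hat u$
does not jump.
\end{proof}

Thus a bubble of index $\nu$ takes $\nu$ dimensions from the principal
component, and $\Phi$ gives back at most one. This is the degree shift
$\nu-1$ of Oh's spectral sequence. Only bubbles of index $2$ can produce
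a boundary that is visible in $B$, and Lemma~\ref{L:degree} will cancel
it.

\begin{prop}
Let $\bN$ be a compact metrizable family of configurations, possibly
taken up to rotation. Let $\Sigma\subset\bN$ be closed, put
$Z=\Phi(\Sigma)$, and assume the following.
\begin{enumerate}
\item[(a)] $Z$ has Hausdorff dimension at most $n-1$.
\item[(b)] $\bN\setminus\Sigma$ is an oriented topological
$(n+1)$-manifold, whose boundary is the disjoint union of two relatively
open sets $\partial_0$ and $\partial_1$.
\item[(c)] The configurations in $\partial_0$ have constant boundary
loops. Over $L\setminus\phi^{-1}(Z)$, the resulting map $\partial_0\to L$
is proper and has constant degree $d\neq0$.
\item[(d)] There is an oriented $n$-manifold $\cY$ of pairs $(u,z)$, with
$z\in\partial D$ and $\partial u\notin K$, such that $(u,z)\mapsto u(z)$
is transverse to $\cM\to L$, $v\mapsto v(1)$. The set $\partial_1$
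consists of all elements of $\cY\times_L\cM$ whose full boundary loop
lies in $K$, and it has the fibre product orientation.
\end{enumerate}
Then $\phi_*[L]=0$.
\end{prop}

\begin{proof}
Choose a finite subcomplex $B_0$ containing $\Phi(\bN)$ and $\phi(L)$. By
(a), the compact set $Z$ has covering dimension at most $n-1$
\cite[Chapter VII]{HW}. Its Borel--Moore homology therefore vanishes in
degree $n$, and the restriction map
\begin{equation} \label{E:injective}
H_n(B_0)\longrightarrow H_n^{\BM}(B_0\setminus Z)
\end{equation}
is injective. The set $U=\Phi^{-1}(B_0\setminus Z)$ is open in
$\bN\setminus\Sigma$, and $\Phi:U\to B_0\setminus Z$ is proper. By (b),
$$\Phi_*[\partial_0\cap U]+\Phi_*[\partial_1\cap U]=0
\quad\text{in } H_n^{\BM}(B_0\setminus Z).$$
By (c), the first term is the image of $d\,\phi_*[L]$ under
\eqref{E:injective}. It remains to show that the second term is zero.

The projection $p:\partial_1\to\cY$ is proper, since $\cM$ is compact.
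Its fibre over $(u,z)$ is the union of the fibres of
$\cM\to L^{\mathrm{ad}}$ over the points $(u(z),g)$ with
$g\in[\partial u]^{-1}K$. By Lemma~\ref{L:degree}, $p$ has degree zero
everywhere.

On $\partial_1$ we have $\Phi=\Psi\circ p$, where $\Psi(u,z)$ is obtained
by averaging a lift of the path $\partial u$ that starts at $z$. Put
$\cY'=\cY\setminus\Psi^{-1}(Z)$ and $F=p(\partial_1\cap U)$. Then $F$ is
closed in $\cY'$, and $\Psi:F\to B_0\setminus Z$ is proper. The class
$p_*[\partial_1\cap U]\in H_n^{\BM}(F)$ maps to zero in
$H_n^{\BM}(\cY')$, because $p$ has degree zero. This map is injective,
because $H_{n+1}^{\BM}(\cY'\setminus F)=0$. So the class itself is zero,
and so is its image under $\Psi_*$.
\end{proof}

\section{Proofs of theorems} \label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:class} for displaceable $L$]
The idea is to deform the constant discs by a Hamiltonian term until no
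solution is left. Apart from bubbling, the resulting moduli space is a
null-cobordism of $L$. We check that the bubbling fits the Proposition.

Let $H_t$ be a compactly supported Hamiltonian that displaces $L$ and
vanishes for $t$ near $0$ and $1$. Identify $D\setminus\{\pm1\}$ with
$\R\times[0,1]$. Following \cite{Gr2, Oh}, put
$\kappa_R=\chi_R(s)H_t\,dt$ for $R\geq0$. Here $\chi_R$ is a compactly
supported bump function with values in $[0,1]$, which is zero for small
$R$ and equals $1$ on $[-R,R]$ for large $R$. Consider the equation
\begin{equation} \label{E:floer}
(du-X_{\kappa_R})^{0,1}=0,\qquad u(\partial D)\subset L .
\end{equation}
A solution with $\mu(u)\leq0$ has nonpositive area, so its energy is at
most the Hofer norm of $H$. If such solutions existed for arbitrarily
large $R$, they would give a Hamiltonian chord from $L$ to itself. Hence
there are none for $R$ near some $R_1$. For small $R$ the only ones are
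the constants, and these are regular.

Perturb $\kappa_R$ generically in the interior of $D$, for $R$ away from
$0$ and $R_1$. The pairs $(R,u)$ with $R\in[0,R_1]$ and
$\mu(u)=-\nu\leq0$ then form a manifold of dimension $n+1-\nu$. Let $\cY$
be the set of triples $(R,u,z)$ with $\mu(u)=-2$, $\partial u\notin K$
and $z\in\partial D$. It has dimension $n$, and for a generic
perturbation its evaluation map is transverse to that of $\cM$.

Let $\bN$ be the space of stable configurations of total index $0$ whose
principal component solves \eqref{E:floer} for some $R\in[0,R_1]$. It is
compact. Let $\partial_0=L$ be the set of constants at $R=0$, and define
$\partial_1$ by (d). Let $\Sigma$ consist of all configurations with
bubbles that are not in $\partial_1$. Gluing shows that $\Sigma$ is
closed and that (b) and (d) hold. Condition (c) holds with $d=\pm1$.

To check (a), take configurations whose bubbles have total index
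$\nu\geq2$, with $k$ nodes on $\partial D$. Then $k\leq\nu/2$, and by
Lemma~\ref{L:average} their image has dimension at most
\begin{equation} \label{E:count}
n+1-\nu+k .
\end{equation}
This is at most $n-1$ unless $\nu=2$ and $k=1$. In that case, if
$\partial u\in K$, then $\Phi$ depends only on $u$ and the bound is again
$n-1$. If $\partial u\notin K$, then the bubble is a single disc in
$\cM$, and the configuration lies in $\partial_1$. The Proposition now
applies.
\end{proof}

For Fano manifolds we need two lemmas. The first is a form of the theorem
of Koll\'ar and Ruan on uniruled varieties; see \cite{HLR}.

\begin{lem} \label{L:GW}
Let $X$ be a Fano manifold. There are an integer $e\geq2$ and a closed
oriented submanifold $C\subset X$ of real codimension $2e-2$ such that
$$d=\sum_{c_1(A)=e}\mathrm{GW}_{0,A}(\mathrm{pt},C)>0 .$$
\end{lem}

\begin{proof}
We use standard facts on rational curves from \cite[Chapters II and
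V]{Ko}. There are rational curves through a very general point $x$, and
all of them are free. Let $e\geq2$ be their minimal anticanonical degree.
Every curve in $X$ has positive degree. So a genus zero stable map of
degree $e$ through $x$ has just one nonconstant component, which is free
and birational onto its image.

The two-pointed stable maps of degree $e$ with first point at $x$
therefore form a nonempty compact unobstructed space of complex dimension
$e-1$. By bend and break, only finitely many of the curves pass through
any given second point. Hence the second evaluation map is generically
finite on each component. Take for $C$ a general intersection of $e-1$
very ample divisors.
\end{proof}

We shall use paths $J_r$, $r\in[0,1]$, of compatible almost complex
structures which are constant for $r\leq1/2$ and end at $J_1=J$. A
\textit{radial disc} is a disc with boundary on $L$ that is holomorphic
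for the domain-dependent structure $J_{|z|}$. Rotations act on radial
discs. We call a nonconstant radial disc \textit{primitive} if no
nontrivial rotation fixes it. The next lemma adapts an argument of
\cite{FHS}.

\begin{lem} \label{L:injective}
Let $u$ be primitive. For $z$ in an open dense subset of $D$ we have
$du(z)\neq0$, and $u(z')\neq u(z)$ for all $z'\neq z$ with $|z'|=|z|$.
\end{lem}

\begin{proof}
In coordinates $z=\exp(s+it)$ the equation reads $u_s+Ju_t=0$, with $J$
independent of $t$. So $u_t$ solves the linearized equation, and its
interior zeros are isolated. It is therefore enough to work on an annulus
$\{r_1\leq|z|\leq r_2\}$ that contains no zeros. There $(s,u)$ is an
immersion, and the required points form an open set.

Suppose that some open set contains none of them. By Baire's theorem, on
a smaller open set we have $u(s,t)=u(s,\tau(s,t))$ for a smooth function
$\tau$ with $\tau\not\equiv t \pmod{2\pi}$. Differentiating gives
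$\tau_su_t+(\tau_t-1)Ju_t=0$ at the point $(s,\tau)$. Hence $\tau-t$ is
locally constant. By unique continuation $u$ is fixed by a nontrivial
rotation, which is a contradiction.
\end{proof}

By Lemma~\ref{L:injective}, the usual transversality argument
\cite[Chapter 3]{MS} applies to primitive discs when $J_r$ is varied for
$1/2<r<1$. For a generic path they are regular, and their evaluation maps
at $0$ and $1$ are transverse to any given countable collection of smooth
maps.

A nonconstant radial disc that is not primitive has the form
$u(z)=w(z^m)$ with $m\geq2$, where $w$ is primitive for the path
$J_{r^{1/m}}$. We take all these paths to be generic at once. If $L$ is
monotone, then $\mu(u)=m\mu(w)$ and $\mu(w)\geq2$, so
\begin{equation} \label{E:cover}
\mu(w)\leq\mu(u)-2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:class} for Fano manifolds]
Here the idea is to open up a rational curve at a point where it meets
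$L$. The discs obtained in this way form an $(n+1)$-dimensional space,
and one of its ends covers $L$ with degree $d$.

Let $e$, $C$ and $d$ be as in Lemma~\ref{L:GW}, with $C$ moved so as to
be transverse to $L$. Choose $J_0$ generic. For $j\geq1$, let $C_j$ be
the set of points joined to $C$ by a chain of $J_0$-holomorphic spheres
of total Chern number $j$. Replacing each chain by a simple one, as in
\cite[Chapter 6]{MS}, we cover $C_j$ by countably many smooth maps from
manifolds of dimension at most
$$\dim C+2j-2=2n-(2e-2j).$$
These maps are transverse to $L$. For $j=e$, the chains other than a
single simple sphere contribute dimension at most $2n-2$. Now choose the
path $J_r$ generic with respect to $C$, to these maps, and to $\cM\to L$.

Let $\bN$ be the space, up to rotation, of stable configurations of total
index $2e$ whose principal component is a radial disc, and which have one
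interior marked point mapped to $C$. The marked point is either $0\in D$
or lies on a tree of spheres attached at $0$. Monotonicity bounds the
area, so $\bN$ is compact. We single out three subsets.
\begin{itemize}
\item The primitive discs without bubbles. They form a manifold of
dimension $n+2e-(2e-2)-1=n+1$.
\item The set $\partial_0$ of constant discs with one simple sphere
attached at $0$, carrying the marked point.
\item The set $\partial_1$ given by (d). Here $\cY$ consists of the
primitive discs $u$ with $\mu(u)=2e-2$, $u(0)\in C$ and
$\partial u\notin K$. We use the rotation to put the node at $z=1$, so
that $\dim\cY=n$.
\end{itemize}
Let $\Sigma$ be the complement of their union.

Gluing at the boundary node gives a collar of $\partial_1$. Along
$\partial_0$ the gluing parameter is complex. Rotations fix the nodal
curves and act on this parameter with weight one, so in the quotient we
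get a collar of $\partial_0$. (This type of boundary is described in
\cite[\S3.8]{FOOO}.) Thus $\Sigma$ is closed, and (b) and (d) hold.

The simple two-pointed spheres of Chern number $e$ with one point on $C$
define a pseudocycle of degree $d$ in $X$. The set $\partial_0$ is its
transverse fibre product with $L$. If $x\in L$ lies in the limit set of
this pseudocycle, then the constant disc at $x$ is the principal
component of an element of $\Sigma$ with $\Phi=\phi(x)$. This proves (c),
up to the sign of $d$.

It remains to prove (a). Given a configuration, let $j\geq0$ be the Chern
number of the chain of spheres leading from the principal component $u$
to the marked point. Let $\nu$ be the total index of all other bubbles,
and $k\leq\nu/2$ the number of nodes on $\partial D$. Then
$\mu(u)=2e-2j-\nu$.

\textit{Suppose that $j=0$}, so that $u(0)\in C$. The primitive or
constant discs $u$ lie in families of dimension $n+2-\nu$. By
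\eqref{E:cover}, the others lie in families of dimension at most $n-\nu$.
We apply Lemma~\ref{L:average}, taking rotations into account.
\begin{itemize}
\item If $u$ is primitive, the bound is \eqref{E:count}. As in the
displaceable case, it can be taken to be $n-1$, except for discs without
bubbles and for $\partial_1$.
\item If $u$ is nonconstant and not primitive, the bound is
$n-1-\nu+k\leq n-1$.
\item If $u$ is constant, then $\nu=2e\geq4$. For $k\geq1$ the bound is
$n+1-\nu+k\leq n-1$, and for $k=0$ it is $n+2-\nu\leq n-2$.
\end{itemize}

\textit{Suppose that $j\geq1$}, so that $u(0)\in C_j$. Now $u$ lies in
families of dimension at most $n+\mu(u)-(2e-2j)=n-\nu$. If $u$ is
nonconstant or $k\geq1$, the image has dimension at most
$n-1-\nu+k\leq n-1$. If $u$ is constant and $k=0$, the bound is $n-\nu$,
which suffices when $\nu>0$. In the last remaining case $u$ is constant,
$\nu=0$ and $j=e$. Then either the configuration lies in $\partial_0$, or
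the value of $u$ lies in a subset of $L$ of dimension at most $n-2$.

This proves (a), and the Proposition applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:class} for $T^*S^n$]
We move $L$ as in \cite{Bu}, but into the quadric
$$Q=\{z_0^2=z_1^2+\dots+z_{n+1}^2\}\subset\C P^{n+1}.$$
Let $V=Q\cap\{z_0=0\}$. The real locus of $Q$ is a Lagrangian sphere,
onto which $Q\setminus V$ deformation retracts. After a fibrewise
rescaling, $L$ fits into a Weinstein neighborhood of this sphere. It is
then monotone in $Q\setminus V$, and the subgroup $K$ defined by discs in
$Q\setminus V$ is the original one. In general $L$ is not monotone in
$Q$. We get around this by placing the constraint inside $V$.

Let $\ell$ be the class of a line, so that $c_1(\ell)=n$ and
$\ell\cdot V=1$. Take $e=n$, and let $C$ be a line in $V$. The lines
through a general point of $Q$ sweep out a hyperplane section, which
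meets $C$ once. So $d=1$.

Take all almost complex structures standard near $V$, and define $\cM$
using discs in $Q\setminus V$. This space is still compact, by positivity
of intersections. Define $\bN$ as in the Fano case, and require in
addition that the total intersection number with $V$ be $1$. The total
class then differs from $\ell$ by a class of index zero in
$Q\setminus V$. So its area is $\omega(\ell)$, and $\bN$ is compact.

Every nonconstant sphere has positive intersection number with $V$. Every
disc has nonnegative intersection number with $V$, which is zero only if
the disc misses $V$. With $j$ as before, there are two possibilities.

If $j=0$, then $u(0)\in C\subset V$, and $u$ accounts for the whole
intersection number. So $u$ is primitive, there are no sphere bubbles,
and all disc bubbles lie in $Q\setminus V$. Each nonconstant one has
index at least $2$, and the count \eqref{E:count} holds as before.

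If $j>0$, then there is exactly one nonconstant sphere, and its class is
$\ell$. The other components lie in $Q\setminus V$ and have total index
zero, so they are constant. The configuration lies in $\partial_0$.

Every nonconstant curve that occurs meets $L$, so it passes through the
region where the almost complex structures may be varied. Transversality
and gluing therefore work as in the Fano case, with $u\cdot V=1$ imposed
on $\cY$. The Proposition applies once more.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:displaceable} and~\ref{T:fano}]
Every element of $K$ has a finite conjugacy class. So every finitely
generated subgroup of $K$ has a centre of finite index, and $K$ is
amenable. By Gromov's mapping theorem \cite[\S3.1]{Gr1}, the map
$H_n(L;\R)\to H_n(G;\R)$ preserves the $\ell^1$-seminorm. It sends $[L]$
to zero by Theorem~\ref{T:class}, so $\|L\|=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:topology}]
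(1) By Theorem~\ref{T:class}, the subgroup $K$ is nontrivial.

(2) Suppose that $f:L\to Y$ is such a map. Then $f_*\pi_1(L)$ has finite
index in $\pi_1(Y)$. So the elements of $f_*K$ have finite conjugacy
classes in $\pi_1(Y)$, and they are trivial. Hence $f$ factors up to
homotopy through $BG$, which gives $f_*[L]=0$, a contradiction.

(3) We use geometrization and the Seifert fibre space theorem; see
\cite{AFW}. If no prime summand of $L$ is aspherical, we are in the
second case. Otherwise $L$ maps with degree one onto an aspherical
summand, so (1) applies. A nontrivial free product with an infinite
factor has no nontrivial finite conjugacy class. Hence $L$ is prime and
aspherical. A finite cover of $L$ has a fundamental group with nontrivial
centre, so $L$ is Seifert fibred.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:real}]
Let $\sigma$ be the real structure. By averaging, choose a K\"ahler form
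$\omega$ in the class $c_1$ with $\sigma^*\omega=-\omega$. Each component
$L$ of the real locus is Lagrangian. A disc $u$ with boundary on $L$
doubles to a sphere of area $2\omega(u)$ and Chern number $\mu(u)$, so
$L$ is monotone. Theorem~\ref{T:fano} and Corollary~\ref{C:topology} now
apply. Finally, every orientable $3$-manifold is spin.
\end{proof}

\end{document}
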